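# Uniqueness of the ground state and half-line duality for critical Temperley–Lieb–Jones chains and the spin-½ Heisenberg antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Evans constructed one pure ground state of the critical Temperley–Lieb–Jones chain at each level $k\ge2$. We prove that it is the only ground state, without assuming translation invariance, and that its excitation spectrum is $[0,\infty)$. We also prove that its half-line algebras are factors in standard form and satisfy Haag duality. The same results hold for the spin-½ Heisenberg antiferromagnetic chain. Uniqueness also holds for the critical three- and four-state quantum Potts chains.

## 1. Results

### 1.1 The models

We study $H=-\sum_{i\in\mathbb Z}e_i$, where the $e_i$ are projections with $e_ie_{i\pm1}e_i=q^{-1}e_i$ and $[e_i,e_j]=0$ for $|i-j|\ge2$. Put $\delta=\sqrt q$. There are three choices of quasi-local algebra $\mathcal A$.

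* **(T) Temperley–Lieb–Jones.** Let $2\le k<\infty$ and $\delta=2\cos\frac{\pi}{k+2}$. Let $X$ generate the unitary Temperley–Lieb–Jones category with loop value $\delta$. The strands $i,\dots,j$ carry $\mathcal A[i,j]=\operatorname{End}(X^{\otimes(j-i+1)})$, which is generated by $e_i,\dots,e_{j-1}$. The inductive limit is $\mathcal A=B_k$.
* **(H) Heisenberg.** Each strand carries $\mathbb C^2$, $e_i=\frac14-\vec S_i\cdot\vec S_{i+1}$, and $q=4$. We rotate every second spin, so that $e_i=\frac12\sum_{a,b}|aa\rangle\langle bb|$. Here $\mathcal A[i,j]$ is the full matrix algebra of the spins $i,\dots,j$.
* **(P) Potts.** Each site $y\in\mathbb Z$ carries $\mathbb C^q$, with $q\in\{2,3,4\}$. The projection $e_{2y-1}$ is onto $q^{-1/2}\sum_a|a\rangle$ at $y$, and $e_{2y}=\sum_a|aa\rangle\langle aa|$ on $y,y+1$.

In (T) and (H), the *site* $y$ consists of the strands $2y-1,2y$. We write $\mathcal A_I$ for the algebra of an interval $I$ of sites, and $x^{(y)}$ for the translate of $x$ by $y$ sites. The algebras of the sites $\le0$ and $\ge1$ are $\mathcal A_-$ and $\mathcal A_+$. They are coupled only by $e_0$.

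The normalized trace is $\operatorname{tr}$; in (T) it is the Markov trace. In (H) and (P) the $e_i$ generate a copy of $B_2$, $B_4$ or $B_\infty$, where $B_\infty$ is defined as in (T) with $\delta=2$.

A *ground state* is a state $\psi$ with $\psi(x^*[H,x])\ge0$ for all local $x$. Its GNS space $(\mathcal H,\Omega)$ carries a Hamiltonian $\mathcal L\ge0$ with $\mathcal Lx\Omega=[H,x]\Omega$. The local vectors $x\Omega$ form a core, and $e^{it\mathcal L}\in\mathcal A''$ [BR, 5.3.19 and 6.2.4]. These facts also hold in (T), since the construction of the dynamics only needs the algebras of disjoint intervals to commute.

### 1.2 What was known

Evans [Ev] proved that in (T) the vacuum-block ground states of finite chains converge to a pure ground state $\omega_k$. He showed that its algebra object in the Drinfeld centre is trivial. For $k=2$ he also proved half-line Haag duality, factoriality and standardness, using free fermions. For $k\ge3$ he left these three properties open, along with spectral gaplessness and the classification of ground states.

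Uniqueness for $q=2$ is due to Araki and Matsui [AM]. For (H), Affleck and Lieb [AL] showed that a unique ground state would be gapless. The standard finite-volume states converge to an extremal ground state with slowly decaying correlations; see Ryan [Ry] and the references there. Ryan records uniqueness as open throughout the critical XXZ regime, except at the free-fermion point. For the spin-1 Heisenberg chain, Tasaki [Ta] recently proved uniqueness among translation-invariant ground states.

On spin chains, half-line Haag duality is known for gapped states [Ma] and for free-fermion states [KMSW]. For translation-invariant pure states on tensor-product chains, it is equivalent to vanishing entropy density [LvL].

### 1.3 What is new

**Theorem A.** *In each of (T), (H) and (P), the Hamiltonian $H$ has exactly one ground state $\omega$. Its GNS Hamiltonian has kernel $\mathbb C\Omega$ and spectrum $[0,\infty)$.*

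No symmetry is assumed of competing ground states. So finite-volume ground states converge to $\omega$ under arbitrary boundary conditions. In (T) we get $\omega=\omega_k$, and Evans's computation of the algebra object covers every ground state.

The uniqueness is, to my knowledge, new whenever $q\ne2$. The restriction $\delta\le2$ is needed, since the analogous spin chains with $\delta=3,4,\dots$ have at least two ground states [ADW].

In (T) and (H), let $\Theta$ be the antilinear reflection that exchanges the strands $i$ and $1-i$. It satisfies $\Theta(e_i)=e_{-i}$, and in (H) it sends matrix units to the corresponding matrix units.

**Theorem B.** *In (T) and (H), let $M_\pm=\mathcal A_\pm''$ in the GNS representation of $\omega$.*

1. *$M_+$ and $M_-$ are factors, and $M_-=M_+'$.*
2. *$\Omega$ is cyclic and separating for $M_\pm$. The modular conjugation satisfies $JxJ=\Theta(x)$ for $x\in\mathcal A_+$.*

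By translation invariance, this is cone Haag duality with zero spread for every $k$. We do not determine the type of $M_\pm$, and we do not treat the transfer-matrix states of [Ev].

**Method.** Section 2 shows that a state of a finite chain with small total excess energy is locally close to one fixed state. Section 3 uses this to construct local operators that cut a bond and glue it back at opposite energy costs. Given any ground state, we cut out a long interval, reset it to low energy, and glue it back. Since energy cannot be extracted from a ground state, the interval already had low energy (Section 4). For Theorem B we show that the canonical purification of $\omega|_{\mathcal A_+}$ has no more energy than $\omega$, and so equals $\omega$ (Section 5).

## 2. Low energy determines the local state

Everything up to and including Lemma 5 also applies to $B_\infty$.

A *coupling* is a finitely supported function $g:\mathbb Z\to[0,1]$. Put
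$$H_g=-\sum_i g_ie_i,\qquad E_g=\min\operatorname{spec}H_g,\qquad \hat H_g=H_g-E_g .$$
If $g$ consists of decoupled pieces, then $\hat H_g$ is the sum of the corresponding operators of the pieces. Indeed, these commute and the trace factorizes over them.

For $s\in[0,1]$, let $g^s$ be the infinite pattern with $g^s_0=s$ and $g^s_i=1$ otherwise. Its Hamiltonian is $H^s=H+(1-s)e_0$. We write $g_n\to g^s$ if $g_n$ eventually agrees with $g^s$ on each finite set.

Let $H^s_N$ be the part of $H^s$ supported in the sites $\Lambda_N=\{-N+1,\dots,N\}$, and put $H_N=H_N^1$. Let $\varphi_{s,N}=\operatorname{tr}(P\,\cdot)/\operatorname{tr}P$, where $P$ is the ground projection of $H_N^s$.

### 2.1 The random-cluster representation

We use the representation of Aizenman and Nachtergaele [AN]. Let the coupling depend piecewise constantly on a time $t\in\mathbb R/\beta\mathbb Z$. Expand the trace of the time-ordered exponential of $-\int H_{g(t)}\,dt$. A term is a finite set $\Gamma$ of events $(i,t)$, which we draw on $\Lambda\times\mathbb R/\beta\mathbb Z$ for a large interval $\Lambda$ of sites.

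* An event $(2y-1,t)$ is a *cut* of the line $y$.
* An event $(2y,t)$ is a *bridge* between the lines $y$ and $y+1$.

The connected components are called *clusters*. The ordered product of the $e_i$ has trace
$$\operatorname{tr}(\Gamma)=q^{\,n_{\rm cl}-n_{\rm cut}-|\Lambda|},\tag{1}$$
where $n_{\rm cl}$, $n_{\rm cut}$ and $n_{\rm br}$ count clusters, cuts and bridges. In (P) this follows by counting colourings. In (T) and (H) the trace is $\delta^{\ell-n_{\rm cut}-n_{\rm br}-2|\Lambda|}$, where $\ell$ is the number of loops of the closed Temperley–Lieb diagram. These loops bound thin neighbourhoods of the clusters, so Euler's formula gives $\ell=2n_{\rm cl}-n_{\rm cut}+n_{\rm br}$.

The normalized weights therefore define the continuum random-cluster measure $\mathbb P$ with cluster weight $q$, cut intensities $g_{2y-1}/q$ and bridge intensities $g_{2y}$.

Now insert operators $x_j\in\mathcal A_{I_j}$ at times $t_j$, on disjoint *slits* $I_j\times\{t_j\}$. The normalized trace with these insertions is
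$$\Big\langle\prod_j x_j(t_j)\Big\rangle=\mathbb E[F],$$
where $F(\Gamma)$ is the trace of the ordered product with the insertions, divided by $\operatorname{tr}(\Gamma)$. The function $F$ has three properties.

* **(F1)** $|F|\le\prod_jC(x_j)$, with constants $C(x_j)$ that depend only on the $x_j$.
* **(F2)** $F$ is determined by the clusters that meet the slits. It factorizes over groups of slits that share no cluster.
* **(F3)** For one slit, $F=f_x(\Pi)$. Here $\Pi$ is the partition of the $2|I|$ line ends just above and below the slit, according to their connections off the slit.

By linearity it suffices to check these on spanning sets, on which we will find $0\le F\le1$.

In (T), use words in the $e_i$. A word adds cuts and bridges, so (1) applies.

In (P) and (H), use matrix units. A matrix unit prescribes colours at the slit, on the lines in (P) and on the strands in (H). If the prescriptions are inconsistent, then $F=0$. Otherwise $F=q^{-a}$ in (P), where $a$ counts the clusters meeting slits, and $F=2^{-a}$ in (H), where $a$ counts the loops meeting slits. For (F3) in (H), note that $\Pi$ determines the pairing of the strand ends, by planarity.

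Let $Q_R=\{-R,\dots,R\}\times[-R,R]$. Let $\mathbb P^\xi_{R,s}$ be the measure in $Q_R$ with couplings $g^s$ and boundary condition $\xi$, where $0$ means free and $1$ means wired. We use the following standard facts for $q\ge1$. See [Gr] for finite graphs, from which they follow by discretizing time, and [Bj, Chapter 2] for the continuum model.

* Given the configuration outside a region, the law inside is the random-cluster measure with the induced boundary condition.
* Given the set of points connected to the boundary, the rest has the free law.
* The measures increase stochastically with the boundary condition and with the bridge intensities. Free measures increase with the region.

Our only input about criticality is a theorem of Duminil-Copin, Li and Manolescu [DLM, Theorem 1.5]. *If $1\le q\le4$ and the ratio of bridge to cut intensity is $q$, the wired measure on $\mathbb Z\times\mathbb R$ has no unbounded cluster.* With the facts above, it gives, for all $s$ and $\xi$,
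$$\mathbb P^\xi_{R,s}(Q_r\leftrightarrow\partial Q_R)\le p(r,R):=\mathbb P^1_{R,1}(Q_r\leftrightarrow\partial Q_R),\qquad \lim_{R\to\infty}p(r,R)=0.\tag{2}$$

### 2.2 A bound for many insertions

**Lemma 1.** *For each local $x$ there are numbers $\varphi_s(x)$, continuous in $s\in[0,1]$, with the following property. Put $\tilde x=x-\varphi_s(x)$. For every $\varepsilon>0$ there is an $R$, independent of $s$, such that*
$$\Big|\Big\langle\prod_{j=1}^m\tilde x^{(y_j)}(t_j)\Big\rangle\Big|\le\varepsilon^m$$
*whenever the boxes $(y_j,t_j)+Q_R$ are disjointly embedded in the cylinder and the coupling in each is the corresponding translate of $g^s$. The number $m$ and the coupling elsewhere are arbitrary.*

*Proof.* Let the slit of $x$ lie in $Q_{r_0}$, and let $r>r_0$. For a partition $\pi$, let $U_\pi$ be the increasing event that $\Pi$ is coarser than or equal to $\pi$. Connections through the boundary condition are counted in $\Pi$. Then
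$$\mathbb P^0_{r,s}(U_\pi)\le\mathbb P^\xi_{r,s}(U_\pi)\le\mathbb P^0_{r,s}(U_\pi)+p(r_0,r).$$
The first inequality is monotonicity. For the second, condition on the set of points connected to $\partial Q_r$. If it misses $Q_{r_0}$, then $\Pi$ is determined by the rest, whose law is free and is dominated by $\mathbb P^0_{r,s}$.

Every function of $\Pi$ is a linear combination of the indicators of the $U_\pi$. Hence
$$|\mathbb E^\xi_{r,s}f_x-\mathbb E^0_{r,s}f_x|\le C'p(r_0,r),$$
with $C'$ depending only on $x$. For $r'>r$, the number $\mathbb E^0_{r',s}f_x$ is an average of numbers $\mathbb E^\xi_{r,s}f_x$. So $\mathbb E^0_{r,s}f_x$ converges uniformly in $s$. Call the limit $\varphi_s(x)$, and fix $r$ such that
$$|\mathbb E^\xi_{r,s}f_{\tilde x}|\le\varepsilon/2\quad\text{for all }\xi,s.\tag{3}$$
Let $C$ be a constant in (F1) for $\tilde x$, valid for all $s$. Choose $R$ with $Cp(r+1,R)\le\varepsilon/2$.

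Put $z_j=(y_j,t_j)$. Call $j$ *good* if no path joins $z_j+Q_{r+1}$ to $z_j+\partial Q_R$, and *bad* otherwise. Let $\mathcal F$ be generated by the configuration outside the small boxes $z_j+Q_r$. It determines which indices are good.

If $j$ is good, the clusters meeting its small box stay in $z_j+Q_R$, however the small boxes are filled. So the cluster count splits additively. Given $\mathcal F$, the configuration in each good small box is therefore independent of those in the other small boxes, and has a law $\mathbb P^\xi_{r,s}$. By (F2), $F$ is a product of one factor for each good box and one factor for all the bad boxes together. Now (3) and (F1) give
$$|\mathbb E[F\mid\mathcal F]|\le\prod_j\big(\varepsilon/2+C\,\mathbf 1_{j\text{ bad}}\big).$$
Condition successively on the exteriors of the large boxes and apply (2). The right side then has expectation at most $\varepsilon^m$. ∎

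We convert this into a norm bound by repeating the insertions in time, as in the multiple-reflection estimates of [FILS].

**Lemma 2.** *Let $x$ be local and self-adjoint, let $R$ be as in Lemma 1, and put $T=R+1$. Let $y_1,\dots,y_m$ be more than $2R$ apart. Suppose that on each $y_j+[-R,R]$ the coupling $g$ is the translate of $g^s$. Then*
$$\Big\|e^{-T\hat H_g}\prod_j\tilde x^{(y_j)}\,e^{-T\hat H_g}\Big\|\le\varepsilon^m .$$

*Proof.* Call this self-adjoint operator $Z$. Lemma 1 with $2nm$ boxes gives
$$\operatorname{tr}Z^{2n}\le\varepsilon^{2nm}\operatorname{tr}e^{-4nT\hat H_g}\le\varepsilon^{2nm}.$$
The trace is faithful, so taking $2n$-th roots and letting $n\to\infty$ proves the claim. ∎

**Corollary 3.**

(a) *Let $g_n\to g^s$, and let $\psi_n$ be states with $\psi_n(\mathbf 1[\hat H_{g_n}>\gamma])\to0$ for every $\gamma>0$. Then $\psi_n\to\varphi_s$. In particular, $\varphi_s=\lim_N\varphi_{s,N}$ is a ground state of $H^s$.*

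(b) *The state $\omega:=\varphi_1$ is translation invariant, and $\varphi_s(x^{(y)})\to\omega(x)$ as $|y|\to\infty$.*

(c) *Let $g_n\to g^1$, and let $g_n'$ be $g_n$ with the coupling of $e_0$ set to zero. Then*
$$E_{g_n'}-E_{g_n}\to\sigma:=\int_0^1\varphi_s(e_0)\,ds .$$

(d) *The GNS Hamiltonian $\mathcal L_s$ of $\varphi_s$ has kernel $\mathbb C\Omega_s$, and $\varphi_s$ is pure.*

*Proof.* (a) For self-adjoint $x$ and large $n$, Lemma 2 and Cauchy–Schwarz give
$$|\psi_n(\tilde x)|\le\varepsilon+2\|\tilde x\|\,\psi_n\big((1-e^{-T\hat H_{g_n}})^2\big)^{1/2},$$
and the last term tends to zero.

(b) Invariance follows by applying (a) to translates of $\varphi_{1,N}$. For the limit, apply Lemma 2 to $H_N^s$ at the site $y$, where the local pattern is $g^1$.

(c) As a function of the coupling $s$ of $e_0$, the ground energy is concave and Lipschitz. For almost every $s$, its derivative is minus the expectation of $e_0$ in any finite-volume ground state. Use (a) and dominated convergence.

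(d) For local $x$, local self-adjoint $V$ and $t\ge0$, we claim that
$$\varphi_{s,N}\big(x^*e^{-t(\hat H^s_N+V)}x\big)\longrightarrow\langle x\Omega_s,e^{-t(\mathcal L_s+V)}x\Omega_s\rangle.\tag{4}$$
For $t=-i\tau$ the left side is the expectation of $x^*e^{i\tau(H_N^s+V)}xe^{-i\tau H_N^s}$, which converges in norm. So (4) holds for imaginary $t$, and the spectral measures converge weakly by Lévy's theorem. Their supports have a common lower bound, so (4) follows for $t\ge0$.

Lemma 2 and (4) give $\|e^{-T\mathcal L_s}\tilde x\Omega_s\|\le\varepsilon$. Since $\varepsilon$ is arbitrary, $\tilde x\Omega_s\perp\ker\mathcal L_s$, and hence $\ker\mathcal L_s=\mathbb C\Omega_s$. An operator in $\mathcal A'$ commutes with $e^{it\mathcal L_s}$. It therefore preserves $\mathbb C\Omega_s$ and is a scalar. ∎

The passage from the kernel to purity is the same as in [Ev].

## 3. Cutting and gluing

Let $\Psi_n$ be unit vectors in representations of $\mathcal A$. We say that they *look like $\varphi$ at $y_n$* if $\langle\Psi_n,x^{(y_n)}\Psi_n\rangle\to\varphi(x)$ for all $x$.

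**Lemma 4 (decoupling).** *Suppose that $\Psi_n$ looks like a pure state $\varphi$ at $y_n$. Let $Y_n$ be uniformly bounded operators such that, for each local $x$, $[Y_n,x^{(y_n)}]=0$ for large $n$. Then*
$$\langle\Psi_n,x^{(y_n)}Y_n\Psi_n\rangle-\varphi(x)\langle\Psi_n,Y_n\Psi_n\rangle\to0 .$$

*Proof.* We may assume $0\le Y_n\le1$. Every limit point of the functionals $x\mapsto\langle\Psi_n,x^{(y_n)}Y_n\Psi_n\rangle$ lies between $0$ and $\varphi$. By purity it is a multiple of $\varphi$. ∎

For local $a$ and $b$, define the local operators
$$D_a=[H,a]+(e_0-\sigma)a,\qquad D'_b=[H,b]-b(e_0-\sigma).$$
Formally, $D_a=(H^0-\sigma)a-aH$ and $D_b'=Hb-b(H^0-\sigma)$. If these are small, then $a$ cuts the bond at energy cost $\sigma$, and $b$ glues it and recovers the same energy.

**Lemma 5 (cutting and gluing).** *There are local operators $a_n,b_n$ with*
$$\omega(a_n^*a_n)=1,\qquad\omega(D_{a_n}^*D_{a_n})\to0,\qquad\omega(a_n^*\cdot a_n)\to\varphi_0,$$
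$$\varphi_0(b_n^*b_n)=1,\qquad\varphi_0(D_{b_n}'^*D'_{b_n})\to0 .$$

*Proof.* Let $(u,v)$ be $(1,0)$ or $(0,1)$, and put $V=(u-v)(e_0-\sigma)$. By Corollary 3(c),
$$\hat H^u_N+V=\hat H^v_N+o(1),$$
where the error is a scalar. In particular $\mathcal L_u+V\ge0$. We show that $0$ lies in its spectrum.

Put $\Phi(s)=\log\operatorname{tr}(e^{-\beta H^u_N}e^{-tH^s_N})$. By Duhamel's formula, $\Phi'(s)=\int_0^t\langle e_0(t')\rangle\,dt'$, where the coupling of $e_0$ is $s$ during $[0,t]$ and $u$ otherwise. The integrand lies in $[0,1]$. For large $N$ and $T\le t'\le t-T$, it is within $\varepsilon$ of $\varphi_s(e_0)$, by Lemma 1. Hence
$$|\Phi'(s)-t\varphi_s(e_0)|\le\varepsilon t+2T .$$
Integrate from $u$ to $v$ and let $\beta\to\infty$. This gives
$$\varphi_{u,N}\big(e^{-t(\hat H^u_N+V)}\big)\ge e^{-\varepsilon t-2T}.$$
By (4), $\langle\Omega_u,e^{-t(\mathcal L_u+V)}\Omega_u\rangle$ obeys the same bound. Letting $t\to\infty$ and then $\varepsilon\to0$ shows that $0\in\operatorname{spec}(\mathcal L_u+V)$.

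Local vectors form a core. So there are local $c_n$ with $\|c_n\Omega_u\|=1$ and $(\mathcal L_u+V)c_n\Omega_u\to0$. This last vector is $D_{c_n}\Omega_1$ when $u=1$, and $D'_{c_n}\Omega_0$ when $u=0$.

Finally, let $\psi_n$ be the normalization of $\varphi_{u,N_n}(c_n^*\cdot c_n)$. If $N_n$ grows fast enough, then $\psi_n-\varphi_u(c_n^*\cdot c_n)\to0$ and $\psi_n((\hat H^v_{N_n})^2)\to0$. Corollary 3(a) gives $\varphi_u(c_n^*\cdot c_n)\to\varphi_v$. ∎

**Lemma 6 (rigidity).** *Let $s\in\{0,1\}$. Suppose that a state $\psi$ agrees with $\varphi_s$ on $\mathcal A_-$ and on $\mathcal A_+$. If $s=1$, suppose also that $\psi(e_0)\ge\omega(e_0)$. Then $\psi=\varphi_s$.*

*Proof.* Fix $\eta>0$, and choose $a$ from Lemma 5 with $\omega(D_a^*D_a)\le\eta^2$. Put $A_y=a^{(y)}a^{(-y)}$ and let $y\to\infty$. By Corollary 3(b), both $\psi$ and $\varphi_s$ look like $\omega$ at $\pm y$. Lemma 4 therefore gives $\psi(A_y^*\cdot A_y)\to\psi$.

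*The energy of $\Lambda_y$ in the cut reference state.* For $N>y$, removing $e_{\pm2y}$ splits $\Lambda_N$ into three pieces. Hence
$$\hat H^s_y\le\hat H^s_N+e_{2y}+e_{-2y}-\sigma_{y,N},$$
where $\sigma_{y,N}\to2\sigma$ as $y,N-y\to\infty$, by Corollary 3(c). Evaluate this in $\varphi_{s,N}(A_y^*\cdot A_y)$ and let $N\to\infty$. With Lemma 4 we obtain
$$\varphi_s(A_y^*\hat H^s_yA_y)\le\big|\varphi_s\big(A_y^*(D_a^{(y)}a^{(-y)}+a^{(y)}D_a^{(-y)})\big)\big|+o(1)\le2\eta+o(1).\tag{5}$$

*Comparison with $\psi$.* Write $\hat H^s_y=h^-+h^+-se_0+c_y$. Here $h^\pm\ge0$ are the shifted Hamiltonians of the two halves of $\Lambda_y$, and $c_y\in[0,1]$.

Removing $e_0$ and $e_{2y}$ from $H_N^s$ gives a shifted Hamiltonian within norm distance $2$ of $\hat H_N^s$. It is a sum of three commuting nonnegative operators, one of which is $h^+$. Evaluating in $\varphi_{s,N}$ and letting $N\to\infty$, we get
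$$\varphi_s\big(a^{(y)*}(h^+)^2a^{(y)}\big)\le(\|[H,a]\|+2\|a\|)^2.$$
The same bound holds for $\psi$, because the operator lies in $\mathcal A_+$. Since $0\le h^+-\min(h^+,L)\le(h^+)^2/L$, replacing $h^+$ by $\min(h^+,L)$ changes $\psi(A_y^*h^+A_y)$ and $\varphi_s(A_y^*h^+A_y)$ by $O(1/L)$, uniformly in $y$.

After this replacement, Lemma 4 removes the factor $(a^*a)^{(-y)}$ in both states. What remains lies in $\mathcal A_+$, where the states agree. Therefore $(\psi-\varphi_s)(A_y^*h^+A_y)\to0$. The same argument applies to $h^-$. With (5), this gives
$$\limsup_y\psi(A_y^*\hat H^s_yA_y)\le2\eta-s\big(\psi(e_0)-\varphi_s(e_0)\big)\le2\eta .$$

A diagonal choice with $\eta\to0$ produces states $\psi_n\to\psi$ and sizes $y_n\to\infty$ with $\psi_n(\hat H^s_{y_n})\to0$. Corollary 3(a) gives $\psi=\varphi_s$. ∎

The algebra $\operatorname{End}(X^{\otimes n})$ is a sum of matrix blocks $\operatorname{End}(V_c)$, where $V_c=\operatorname{Hom}(c,X^{\otimes n})$ and $c$ is simple. We need the following fact.

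$(*)$ *The ground energy of a chain of $n$ strands is attained in the block $\mathbf 1$ if $n$ is even, and in the block $X$ if $n$ is odd.*

Indeed, the product $p=e_1e_3\cdots$ of $\lfloor n/2\rfloor$ generators lies in that block. By (1), inserting one generator multiplies each weight by at least $1/q$. So $\operatorname{tr}(pe^{-\beta H_g})\ge q^{-n}\operatorname{tr}e^{-\beta H_g}$, and letting $\beta\to\infty$ proves $(*)$.

**Lemma 7 (low levels in every block).** *There are numbers $\kappa_N\to0$ such that, for large $N$, $\hat H_N$ has two orthonormal eigenvectors with eigenvalues at most $\kappa_N$ in every block of $\mathcal A_{\Lambda_N}$.*

*Proof.* It suffices to treat one fixed even simple object $c$ in $B_k$, for $k\le\infty$. In (T) there are only finitely many such $c$. In (H) and (P) there is a single block, and it contains the block $c=\mathbf 1$ of the Temperley–Lieb subalgebra.

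The shift $e_i\mapsto e_{i+1}$ is an automorphism of $B_k$. So Corollary 3 and Lemmas 4 and 5 apply at every bond, odd or even.

Choose an even $m$ with $\dim\operatorname{Hom}(c,X^{\otimes m})\ge2$. Remove $m-1$ bonds $i_1,\dots,i_{m-1}$ to split $\Lambda_N$ into $m$ pieces of odd lengths $n_j$, all tending to infinity. By $(*)$, each piece has a ground vector $v_j\in\operatorname{Hom}(X,X^{\otimes n_j})$. The space
$$G_N=\{(v_1\otimes\dots\otimes v_m)f:\ f\in\operatorname{Hom}(c,X^{\otimes m})\}\subset V_c$$
has dimension at least two and consists of ground vectors of the cut chain.

Let $\Psi_N\in G_N$ be any unit vectors. By Corollary 3(a), they look like $\varphi_0$ at each removed bond. By Corollary 3(c),
$$\Big(\hat H_N+\sum_j(e_{i_j}-\sigma)\Big)\Psi_N\to0 .$$
Fix $b$ from Lemma 5 with $\varphi_0(D_b'^*D'_b)\le\eta^2$. Let $\mathbf b$ be the product of its translates to the removed bonds. Commuting $\hat H_N$ through $\mathbf b$ and using Lemma 4 gives
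$$\|\mathbf b\Psi_N\|\to1,\qquad\limsup_N\|\hat H_N\mathbf b\Psi_N\|\le(m-1)\eta .$$
These estimates hold for every choice of the $\Psi_N$, so they hold uniformly on the unit sphere of $G_N$. Apply the min–max principle to $\mathbf bG_N\subset V_c$ and let $\eta\to0$. ∎

## 4. Proof of Theorem A

Let $\psi$ be any ground state of $H$, with GNS data $(\mathcal H,\Omega,\mathcal L)$.

Choose an orthonormal eigenbasis $(v_j)$ of $\hat H_N$ in the direct sum of the blocks of $\mathcal A_{\Lambda_N}$. Let $v_j$ lie in the block $c(j)$ and have eigenvalue $\epsilon_j$. Let $w_{c,1},w_{c,2}$ be the vectors of Lemma 7. Define the *reset operators*
$$W_{j\alpha}=2^{-1/2}|w_{c(j),\alpha}\rangle\langle v_j|\in\mathcal A_{\Lambda_N},\qquad\alpha=1,2 .$$
They satisfy $\sum W_{j\alpha}^*W_{j\alpha}=1$.

Sum the inequalities $\psi(W_{j\alpha}^*[H,W_{j\alpha}])\ge0$. Each of the two boundary bonds contributes at most $1$. So for large $N$,
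$$\psi(\hat H_N)\le\kappa_N+2\le3.\tag{6}$$

**Step 1: $\psi$ looks like $\omega$ at infinity.** Suppose not. Then there are a self-adjoint local $x$ with $\omega(x)=0$ and a number $\varepsilon>0$ such that $\psi(x^{(y)})\ge2\varepsilon$ for infinitely many $y$. Take $R,T$ from Lemma 2, and choose such sites $y_1,y_2,\dots$ more than $2R$ apart. Put
$$\bar x_n=\frac1n\sum_{j\le n}x^{(y_j)},\qquad P=\mathbf 1[\hat H_N\le L],$$
with $N$ large depending on $n$.

Let $m$ be even and expand $\bar x_n^m$. At most a fraction $m^2/n$ of the terms have a repeated index, and Lemma 2 applies to the others. Together with Jensen's inequality, this gives
$$\|P\bar x_nP\|^m\le\|P\bar x_n^mP\|\le e^{2TL}\varepsilon^m+\frac{m^2}{n}\|x\|^m .$$
By (6), $\psi(1-P)\le3/L$, and so
$$2\varepsilon\le\psi(\bar x_n)\le\|P\bar x_nP\|+2\|x\|\sqrt{3/L}.$$
Let $n\to\infty$, then $m\to\infty$, then $L\to\infty$. We get $2\varepsilon\le\varepsilon$, a contradiction.

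Separated insertions are used for a similar purpose in [Ta]. This step already gives uniqueness among translation-invariant ground states. The remaining steps exclude localized defects.

**Step 2: cut.** Put
$$\mathcal L^{[y]}=\mathcal L+e_{2y}+e_{-2y}-2\sigma .$$
For a fixed $a$ from Lemma 5 and large $y$,
$$\mathcal L^{[y]}a^{(y)}a^{(-y)}\Omega=\big(D_a^{(y)}a^{(-y)}+a^{(y)}D_a^{(-y)}\big)\Omega .$$
Let $y\to\infty$, and use Step 1 and Lemma 4. The vector $a^{(y)}a^{(-y)}\Omega$ has norm tending to $1$. It looks like $\psi$ at $0$ and like $\omega(a^*\cdot a)$ at $\pm y$. The displayed vector has norm at most $2\omega(D_a^*D_a)^{1/2}+o(1)$.

A diagonal choice therefore gives $y_n\to\infty$ and local unit vectors $\Psi_n$ such that

* $\mathcal L^{[y_n]}\Psi_n\to0$;
* $\Psi_n$ looks like $\psi$ at $0$;
* $\Psi_n$ looks like $\varphi_0$ at $\pm y_n$.

This sequence is fixed from now on.

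**Step 3: reset.** Use the reset operators with $N=y_n$. Let $\mathcal R_n$ be an auxiliary Hilbert space with orthonormal basis $|j,\alpha\rangle$. Define $G_n\ge0$ on it by $G_n|j,\alpha\rangle=\epsilon_j|j,\alpha\rangle$. This operator records the energy removed by the reset. Put
$$\Psi_n'=\sum_{j,\alpha}W_{j\alpha}\Psi_n\otimes|j,\alpha\rangle\in\mathcal H\otimes\mathcal R_n .$$
These unit vectors have four properties.

(i) *$(\mathcal L^{[y_n]}+G_n)\Psi'_n\to0$.* Indeed,
$$[\mathcal L^{[y_n]},W_{j\alpha}]=[\hat H_{y_n},W_{j\alpha}]=(\kappa_{j\alpha}-\epsilon_j)W_{j\alpha},$$
where $0\le\kappa_{j\alpha}\le\kappa_{y_n}$.

(ii) *The distribution of $G_n$ in $\Psi'_n$ equals that of $\hat H_{y_n}$ in $\Psi_n$.* This holds because $\sum_\alpha W_{j\alpha}^*W_{j\alpha}=|v_j\rangle\langle v_j|$.

(iii) *The reduced density matrix of $\Psi'_n$ on $\mathcal R_n$ has norm at most $1/2$.* Since $w_{c,1}\perp w_{c,2}$, it has the form $\rho\otimes\frac12 1_{\mathbb C^2}$.

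(iv) *$\Psi_n'$ looks like $\varphi_0$ at $\pm y_n$.* The reset does not change expectations outside $\Lambda_{y_n}$. Inside, the new state has $\hat H_{y_n}\le\kappa_{y_n}$. Take its product with a ground state of a long adjacent interval, and extend the product to $\mathcal A$. Corollary 3(a) shows that, on the inner side of each cut, the new state converges to the corresponding half of $\varphi_0$. Thus every limit point at either cut agrees with $\varphi_0$ on $\mathcal A_-$ and on $\mathcal A_+$. By Lemma 6 it equals $\varphi_0$.

**Step 4: glue.** Fix $\eta>0$ and choose $b$ from Lemma 5 with $\varphi_0(D_b'^*D'_b)\le\eta^2$. Write $y=y_n$ and $\Xi_n=b^{(y)}b^{(-y)}\Psi'_n$. Then
$$(\mathcal L+G_n)\Xi_n=b^{(y)}b^{(-y)}(\mathcal L^{[y]}+G_n)\Psi_n'+\big(D_b'^{(y)}b^{(-y)}+b^{(y)}D_b'^{(-y)}\big)\Psi'_n .$$
By (i), (iv) and Lemma 4, this vector has norm at most $2\eta+o(1)$. The operators $\mathcal L$ and $G_n$ commute, and both are nonnegative. Here we use that $\psi$ is a ground state. Hence
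$$\|\mathcal L\Xi_n\|\le2\eta+o(1),\qquad\|G_n\Xi_n\|\le2\eta+o(1).\tag{7}$$
Lemma 4 also gives, for any uniformly bounded operators $Y_n$ on $\mathcal R_n$,
$$\langle\Xi_n,Y_n\Xi_n\rangle-\langle\Psi'_n,Y_n\Psi'_n\rangle\to0.\tag{8}$$

Take $Y_n=\mathbf 1[G_n>\gamma]$. By (ii), (7) and (8),
$$\limsup_n\,\langle\Psi_n,\mathbf 1[\hat H_{y_n}>\gamma]\Psi_n\rangle\le4\eta^2/\gamma^2 .$$
The left side does not depend on $\eta$, so it is zero. By Corollary 3(a), $\Psi_n$ looks like $\omega$ at $0$. It also looks like $\psi$ there. Therefore $\psi=\omega$, which proves uniqueness.

**Step 5: the spectrum.** By Corollary 3(d), $\ker\mathcal L=\mathbb C\Omega$. Suppose that $\mathcal L\ge\gamma>0$ on $\Omega^\perp$. Write $\Xi_n=\Omega\otimes\chi_n+\Xi_n^\perp$, with $\Xi_n^\perp\in\Omega^\perp\otimes\mathcal R_n$. By (7) and (8),
$$\|\chi_n\|^2\ge1-4\eta^2/\gamma^2-o(1).$$
Now take $Y_n$ in (8) to be the projection onto $\mathbb C\chi_n$. With (iii), this gives $\|\chi_n\|^2\le\frac12+o(1)$, which is a contradiction for small $\eta$. So $\mathcal L$ has arbitrarily small positive spectral values.

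The spectrum is also closed under addition, by the classical clustering argument of Borchers. If local vectors $x\Omega$ and $z\Omega$ are approximate eigenvectors for $\lambda$ and $\mu$, then by Lemma 4 the vector $xz^{(y)}\Omega$ is one for $\lambda+\mu$ when $y$ is large. A closed additive subset of $[0,\infty)$ with arbitrarily small positive elements is all of $[0,\infty)$. ∎

## 5. Proof of Theorem B

We work in the GNS representation of $\omega$. By uniqueness, $\omega$ is invariant under the shift by one strand. Let $U$ implement translation by one site, with $U\Omega=\Omega$.

### 5.1 The two halves generate everything

**Proposition 8.** *$M_-\vee M_+=\mathcal B(\mathcal H)$. In particular, $M_\pm$ are factors.*

In (H) this is just purity. In (T) it needs proof, because $e_0$ does not lie in the C\*-algebra generated by $\mathcal A_-$ and $\mathcal A_+$.

*Proof in (T).* Let $\mathcal N_n=\{e_i:i\ne2n\}'=U^n\mathcal N_0U^{-n}$. We must show that $\mathcal N_0=\mathbb C$. Let $P_n$ be the central projection of $\mathcal A[1,2n]$ onto the block $\mathbf 1$.

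*(a) There is $\lambda>0$ such that, for all local $x,x',z$,*
$$\omega(z^{(n)}xP_nx')\longrightarrow\lambda\,\omega(z)\,\omega(xx').\tag{9}$$

We count separating loops, as in [Ev]. We may assume that $x,x',z$ are words. Use the expansion of Section 2.1 for the Gibbs state of $H_N$; its limit as $\beta\to\infty$ and then $N\to\infty$ is $\omega$.

Insert the three words into the loop diagram, drawn on the sphere. The operator $P_n$ sits on a segment crossing $2n$ strands. Let $\nu$ be the number of loops that separate the endpoints of this segment. It is even.

Projection onto the $\mathbf 1$-isotypic part is a natural transformation, so cups and caps slide through the segment. We may therefore move the segment until it crosses each separating loop once and crosses no other loop. Thus inserting $P_n$ multiplies the value of the diagram by
$$\lambda_\nu=\delta^{-\nu}\dim\operatorname{Hom}(\mathbf 1,X^{\otimes\nu})\in[0,1].$$
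The dimension counts closed walks from an end vertex of the graph $A_{k+1}$, which has norm $\delta$. By Perron–Frobenius, $\lambda_\nu$ tends to some $\lambda>0$ along even $\nu$.

We claim that $\nu\to\infty$ in probability as $n\to\infty$, uniformly for large $N$ and $\beta$. The regions between the loops are thickened clusters and dual clusters. The shift by one strand exchanges the two kinds and preserves the trace, so (2) bounds crossings of both kinds.

Given $m$, we can thus choose $m$ nested squares around the supports of $x,x'$ and the left endpoint such that, with probability as close to $1$ as we wish, the closure of no region meets two of the squares. For large $n$, the right endpoint and $z^{(n)}$ lie outside all the squares. The two endpoints are joined by a chain of $\nu+1$ adjacent regions, and this chain meets every square. Hence $\nu+1\ge m$, which proves the claim.

Since $0\le F\le1$ for words, it follows that $\omega(z^{(n)}xP_nx')-\lambda\,\omega(z^{(n)}xx')\to0$. Lemma 4 now gives (9).

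*(b) The set $\{S\Omega:S\in\mathcal N_0\text{ unitary}\}$ is precompact.*

There are conditional expectations
$$\mathsf C_n:\mathcal A[1-n,n]\to\mathcal A[1-n,0]\otimes\mathcal A[1,n]$$
with $x\le C\,\mathsf C_n(x)$ for $x\ge0$, where $C=(k+1)^4$. To construct $\mathsf C_n$, first pinch by the minimal projections of the abelian relative commutant $\bigoplus_{c,d}\operatorname{End}(c\otimes d)$. There are at most $(k+1)^3$ of them. Then, for each pair $c,d$, average over the at most $k+1$ summands of $c\otimes d$.

Let $\chi$ be a limit point of the states $\omega\circ\mathsf C_n$. The vector state of $S\Omega$ agrees with $\omega$ on the range of $\mathsf C_n$, so it is at most $C\chi$. Restrict this inequality to the summand $\mathcal B(\mathcal H)$ of $\mathcal A^{**}$. It becomes $|S\Omega\rangle\langle S\Omega|\le C\varrho$, for a trace-class operator $\varrho$ independent of $S$. This implies precompactness.

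*(c) Conclusion.* Put $p=e_1e_3\cdots e_{2n-1}$. Both $p\mathcal N_0'p$ and $p\mathcal N_n'p$ are generated by $p\mathcal A(-\infty,0]$ and $p\mathcal A[2n+1,\infty)$. Taking commutants on $p\mathcal H$ gives $\mathcal N_0p=\mathcal N_np$.

So for each unitary $S\in\mathcal N_0$ there is a unitary $S_n\in\mathcal N_n$ with $Sp=S_np$. Both commute with $\mathcal A[1,2n]$, in which $p$ has central support $P_n$. Hence $SP_n=S_nP_n$.

By (b), along a subsequence $\zeta_n=U^{-n}S_n^*\Omega$ converges to a vector $\zeta$. Each local $x$ commutes with $S_n$ for large $n$. Approximating $\zeta$ by local vectors and using (9), we get
$$\langle x\Omega,S_nP_nx'\Omega\rangle=\langle xU^n\zeta_n,P_nx'\Omega\rangle\longrightarrow\lambda\langle\zeta,\Omega\rangle\langle x\Omega,x'\Omega\rangle .$$
On the other hand, (9) with $z=1$ says that $P_n\to\lambda1$ weakly, so $SP_n\to\lambda S$ weakly. Therefore $S=\langle\zeta,\Omega\rangle1$. ∎

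### 5.2 The ground state is a canonical purification

The next argument combines reflection positivity of ground vectors [KLS] with the maximality of canonical purifications, an idea that goes back to Woronowicz [Wo].

Bending the left $n$ strands gives a representation of $\mathcal A[1-n,n]$ on $L^2(\mathcal A[1,n],\operatorname{tr})$. In it:

* $x\in\mathcal A[1,n]$ acts by left multiplication;
* $\Theta(x)$ acts by right multiplication by $x^*$;
* $e_0$ acts as the trace-preserving conditional expectation $\mathsf E$ onto $\mathcal A[2,n]$.

In (T) this is the block $\mathbf 1$, and in (H) it is the defining representation. In both cases it attains the ground energy of the chain on these $2n$ strands, by $(*)$ in the case of (T).

Let $h$ be the Hamiltonian of the strands $1,\dots,n$. The maps $\zeta\mapsto e^{-th}\zeta e^{-th}$ and $e^{te_0}=1+(e^t-1)\mathsf E$ preserve positive elements for $t\ge0$. By Trotter's formula, so does the ground projection. Hence there is a ground vector of the form $\tau_n^{1/2}$, with $\tau_n\ge0$ and $\operatorname{tr}\tau_n=1$.

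By Corollary 3(a), the vector states of $\tau_n^{1/2}$ converge to $\omega$. In particular $\omega(\Theta x)=\overline{\omega(x)}$ for $x\in\mathcal A_+$.

Let $\rho_n$ be the density of $\omega$ on $\mathcal A[1,n]$. Let $\hat\omega_n$ be the vector state of $\rho_n^{1/2}$, extended arbitrarily to $\mathcal A$.

**Proposition 9.** *$\hat\omega_n\to\omega$.*

*Proof.* The state $\hat\omega_n$ agrees with $\omega$ on $\mathcal A[1,n]$ and on $\mathcal A[1-n,0]$. By Lemma 6 with $s=1$, it suffices to show that $\hat\omega_n(e_0)\ge\omega(e_0)$.

For $N>n$, let $\mathsf F:\mathcal A[1,N]\to\mathcal A[1,n]$ be the normalized partial trace. It maps $\mathcal A[2,N]$ into $\mathcal A[2,n]$. For densities $\tau,\tau'$, the Lieb–Uhlmann monotonicity theorem [Uh] states that
$$\operatorname{tr}(\tau^{1/2}\tau'^{1/2})\le\operatorname{tr}\big((\mathsf F\tau)^{1/2}(\mathsf F\tau')^{1/2}\big).$$
Also, $\|\mathsf E\tau^{1/2}\|_2$ is the maximum of the left side over densities $\tau'\in\mathcal A[2,N]$. Therefore
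$$\|\mathsf E\tau_N^{1/2}\|_2^2\le\|\mathsf E(\mathsf F\tau_N)^{1/2}\|_2^2 .$$
As $N\to\infty$, the left side tends to $\omega(e_0)$. Since $\mathsf F\tau_N\to\rho_n$, the right side tends to $\hat\omega_n(e_0)$. ∎

### 5.3 Haag duality

Put $M=M_+$. Take its standard form, with conjugation $J$ [Ha], and let $\xi$ be the vector in the positive cone that represents $\omega|_M$. We use the Pusz–Woronowicz formula, which holds for every normal state of a von Neumann algebra [PW, Ya]:
$$\langle\xi,xJxJ\xi\rangle=\frac1\pi\int_0^\infty\inf_{z\in M}\Big\{\omega\big((x-z)^*(x-z)\big)+t^{-1}\omega(zz^*)\Big\}\frac{dt}{\sqrt t}.$$

Let $x\in\mathcal A_+$ be local. The same formula with $\mathcal A[1,n]$ in place of $M$ computes $\hat\omega_n(x\Theta(x))$. By Kaplansky's density theorem, the infima over $\mathcal A[1,n]$ decrease to the infimum over $M$. They are bounded by $\|x\|^2\min(1,t^{-1})$. Dominated convergence, Proposition 9 and polarization give
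$$\omega(z\,\Theta(x))=\langle\xi,zJxJ\xi\rangle,\qquad x,z\in\mathcal A_+ .$$

By Proposition 8, $\Omega$ is cyclic for $M_-\vee M_+$. Since $M$ is a factor, $\xi$ is cyclic for $M\vee JMJ$. The last identity therefore defines a unitary that identifies $\Omega$ with $\xi$, $z$ with $z$, and $\Theta(x)$ with $JxJ$. Thus $M_-=JMJ=M'$, which proves part 1 of Theorem B.

### 5.4 The ground vector is cyclic and separating

Let $f\in M$ be the projection onto $\overline{M'\Omega}$. Then $f'=JfJ$ projects onto $\overline{M\Omega}$.

The operator $K=\mathcal L+e_0$ is nonnegative and implements the dynamics of the cut chain. That dynamics preserves $M_+$ and $M_-$. The Borchers–Arveson theorem [BR, 3.2.46] gives operators $K_\pm\ge0$, affiliated with $M_\pm$, that implement its restrictions to these algebras.

By Proposition 8, $K=K_++K_-+\text{const}$. Since $K_\pm$ commute and are nonnegative, $\Omega$ lies in both their domains. Now $K\Omega=e_0\Omega$, while $K_+\Omega\in f'\mathcal H$ and $K_-\Omega\in f\mathcal H$. Hence
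$$(1-f)(1-f')e_0\Omega=0.\tag{10}$$

Put $\mathcal K_j=\overline{\mathcal A[j,\infty)\Omega}$, so that $\mathcal K_1=f'\mathcal H$. We show that $\mathcal K_0=\mathcal K_1$.

*Case (H).* We have $e_0=\frac12\sum_{a,b}u_{ab}Ju_{ab}J$, where the $u_{ab}$ are the matrix units of spin $1$. Put $z_{ab}=(1-f)u_{ab}$. By (10), the vectors $z_{ab}Jz_{ab}J\Omega$ sum to zero. They lie in the positive cone, so each is zero.

For $z\in M$ we have $\|zJzJ\Omega\|=\|\Delta^{1/4}fz^*zf\Omega\|$, where $\Delta$ is the modular operator of $\omega$ on $fMf$. Hence $z_{ab}f=0$. So $f$ commutes with spin $1$, and $f'$ commutes with spin $0$. This gives $\mathcal K_0=\mathcal K_1$.

*Case (T).* Consider the sesquilinear form $B(x,z)=\langle xJzJ\Omega,e_0\Omega\rangle$ on $M$. For local $x$, Proposition 9 gives
$$B(x,x)=\lim_n\operatorname{tr}\big(x\rho_n^{1/2}x^*\,\mathsf E\rho_n^{1/2}\big)\ge0 .$$
By Kaplansky's theorem, $B$ is positive on all of $M$.

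By (10), $B(z,z)=0$ for $z\in(1-f)M$. Cauchy–Schwarz then gives $B(x,z)=0$ for all $x\in M$ and all such $z$. The corresponding vectors $xJzJ\Omega$ are total in $(1-f')\mathcal H$. So $e_0\Omega\in\mathcal K_1$, and by shift invariance $e_j\Omega\in\mathcal K_{j+1}$ for every $j$.

Since $e_j$ commutes with $\mathcal A[j+2,\infty)$, it follows that $e_j\mathcal K_{j+2}\subset\mathcal K_{j+1}$. By induction, $e_0e_1\cdots e_m\Omega\in\mathcal K_1$ for all $m\ge0$. By Jones's normal form for words [Jo], the local part of $\mathcal A[0,\infty)$ is spanned by elements $w$ and $we_0e_1\cdots e_m$ with $w\in\mathcal A[1,\infty)$. Hence $\mathcal K_0=\mathcal K_1$.

In both cases, shift invariance shows that all the $\mathcal K_j$ coincide. Their union is dense, so $f'=1$, and then $f=1$. Thus $\Omega$ is cyclic and separating. It lies in the positive cone, so its modular conjugation is $J$. This proves part 2 of Theorem B. ∎
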